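# Stability and complete classification of translation-invariant gapped spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two results for translation-invariant, finite-range spin chains with a unique gapped ground state. First, the gap is stable under all sufficiently small short-range perturbations. Second, we classify these chains, and continuous families of them, with any compact Lie group of on-site unitary symmetries. The deformations keep finite range and invariance under translation by one site. This proves the Chen–Gu–Wen classification by $H^2(G,U(1))\times\widehat G$ without a matrix product assumption, and the translation-invariant form of Kitaev's prediction for families in one dimension.

## 1. Results

Let $\mathcal A$ be the quasi-local algebra on $\mathbb Z$ with finite-dimensional on-site space $\mathfrak h$, and let $\tau$ be the shift. A *decay function* is a nonincreasing $f:\mathbb N_0\to[0,\infty)$ that decays faster than every power. An *$f$-decaying interaction* is a formal sum $H=\sum_I H_I$ over finite intervals, with $H_I=H_I^*\in\mathcal A_I$ and $\|H_I\|\le f(|I|)$.

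A state $\omega$ is a *ground state* if $\omega(A^*[H,A])\ge0$ for all finitely supported $A$. It has *gap* $\gamma>0$ if
$$\omega(A^*[H,A])\ge\gamma\big(\omega(A^*A)-|\omega(A)|^2\big).\tag{1}$$
We call $H$ *gapped* if it has exactly one ground state and that state has a gap. We identify a self-adjoint operator $h$ with the interaction $H=\sum_j\tau^j(h)$.

**Theorem A (stability).** Let $h$ be finitely supported. Suppose that $H$ has only one translation-invariant ground state, and that this state has a gap. Then for every decay function $f$ there are $\varepsilon,\gamma'>0$ such that, for every $\varepsilon f$-decaying interaction $V$, the interaction $H+V$ has a unique ground state, with gap $\gamma'$.

The perturbation need not be translation invariant. The uniqueness hypothesis matters: the all-up state of the Ising ferromagnet satisfies (1), but an arbitrarily small opposing field destroys it.

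Fix a compact Lie group $G$, possibly finite, with character group $\widehat G$. Fix also a connected finite simplicial complex $X$.

- A *family* consists of a unitary representation of $G$ on $\mathfrak h$ and a continuous map $x\mapsto h_x$ from $X$ to the gapped $G$-invariant elements of some $\mathcal A_{[-R,R]}$.
- A *homotopy* is a family over $X\times[0,1]$, possibly with larger $R$.
- *Stacking* is the operation $h\otimes1+1\otimes h'$.
- A *trivial chain* is a constant family with a one-site interaction whose ground vector is fixed by $G$.

Two families are in the same *phase* if they become homotopic after stacking each with a trivial chain and identifying the on-site representations unitarily. Sites are never blocked. Phases form a commutative monoid under stacking.

**Theorem B (classification).** There is an isomorphism $\operatorname{Ind}=(\sigma,q,t,c_1,\delta)$ from the monoid of phases onto
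$$H^2(G,U(1))\times\widehat G\times H^1(X;\widehat G)\times H^2(X;\mathbb Z)\times H^3(X;\mathbb Z).$$

Here $H^2(G,U(1))$ is Borel group cohomology. The five components are the SPT index, the charge per site, the Thouless class, the Chern class per site, and the Dixmier–Douady (higher Berry) class. By Theorem A and compactness, the gap is uniformly positive along every homotopy.

For $X$ a point, the phases are $H^2(G,U(1))\times\widehat G$. Without symmetry, any two such gapped chains are therefore joined, after adding trivial chains, by a translation-invariant gapped path of fixed finite range.

### Previous results

*Stability* was known for frustration-free models satisfying local topological order and gap conditions [BH, MZ, NSY2], for perturbations of classical models and the AKLT chain [Y], and for free fermions [DS]. Theorem A assumes no such structure.

*Single chains.* The classification was proposed in [CGW] using matrix product states (MPS); see also [SPC]. Translation-invariant finite-range paths were constructed for classes of frustration-free models [BO, O1]. Ogata defined $\sigma$ for general gapped chains [O2]. It is a complete invariant of short-range entangled states when translation symmetry is dropped [KSY, CDJ]. De Roeck, Fraas and de O. Carvalho proved that gapped ground states of chains are short-range entangled [DFC]. The resulting paths have infinite range and break translation invariance.

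*Families.* Loops of invertible states were classified in [BDFJ]. Kubota constructed Kitaev's spectrum from smooth families of almost local invertible Hamiltonians [Ku]. With translation symmetry, his split injectivity theorem identifies a direct summand of the group of phases. For translation-invariant injective MPS without symmetry, the classification by $H^2(X;\mathbb Z)\times H^3(X;\mathbb Z)$ is due to Spiegel et al. [S+]. The degree-three class goes back to [KSp], and its description by gerbes of MPS appears in [OR]. Goller, Singh, Spiegel and Venuti constructed $t$ for MPS, without a completeness statement [GSSV].

Theorem B gives the complete answer for arbitrary gapped translation-invariant finite-range chains, using only finite-range homotopies. We obtain no bound on the range or on the size of the added trivial chains.

### Method

We start from the key idea of [GSSV]. The virtual symmetry operators of an MPS jump when the bond dimension changes, but become continuous when weighted by the Schmidt coefficients. Haar averaging then makes their 2-cocycle locally constant, and a $\widehat G$-valued Čech cocycle remains.

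At infinite bond dimension, weighted continuity becomes strong operator continuity. This lets us carry the construction over to every gapped chain (§4). We then use it in reverse. When the obstructions vanish, the local lifts glue and give a symmetric way to cut the whole family. A coherent superposition of cuts, with density rising from 0 to 1, disentangles the state without breaking translation invariance (§5). Stability (§3) turns this path of states into a finite-range homotopy.

## 2. Tools

Let $E_I$ be the normalized partial trace onto $\mathcal A_I$. An operator $A$ is *$f$-local at $j$* if $\|A\|\le f(0)$ and $\|A-E_{[j-r,j+r]}A\|\le f(r)$ for all $r$. "Uniformly local" means that one $f$ serves for all the operators concerned. A sum $\sum_jh_j$ of self-adjoint operators uniformly local at $j$ becomes an interaction by telescoping. The symbol $f'$ denotes a decay function that depends only on the bounds in the hypotheses and may change from line to line.

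The operators local at $0$ form a Fréchet space $\mathcal A_\infty$, with seminorms $\|A\|+\sup_r r^k\|A-E_{[-r,r]}A\|$. The $f$-local ones form a compact set, on which the topology is the norm topology. Every compact subset of $\mathcal A_\infty$ lies in such a set. The map $[H,\cdot]$ is continuous on $\mathcal A_\infty$, so (1) extends to $\mathcal A_\infty$.

A *generator* is an interaction $F(s)$, measurable in $s\in[0,1]$ and $f$-decaying uniformly in $s$. For finite $I$, let $U_I$ be the time-one unitary generated by $\sum_{J\subset I}F_J(s)$, and put $\alpha_I(A)=U_I^*AU_I$. We use three standard consequences of Lieb–Robinson bounds [BMNS, NSY1, KS].

**(F1)** The limits $\alpha_I$ exist for infinite intervals. We call $\alpha=\alpha_{\mathbb Z}$ a *locally generated automorphism* (LGA). LGAs form a group. If $A$ is $f$-local at $j$, then $\alpha_I^{\pm1}(A)$ is $f'$-local at $j$ and lies within $f'(\operatorname{dist}(j,I^c))$ of $\alpha^{\pm1}(A)$. If $F$ is $\varepsilon f$-decaying with $\varepsilon\le1$, then $\alpha_I(A)-A$ is $\varepsilon f'$-local. These operators are norm-continuous under termwise convergence of generators with a common decay function.

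**(F2)** Cut $I$ between $b$ and $b+1$ into $I_1$ and $I_2$. The unitaries
$$v_{I,b}=(U_{I_1}\otimes U_{I_2})U_I^*$$
have norm limits for infinite $I$. They are $f'$-local at $b$, are continuous in $F$, and satisfy $\|v_{I,b}-v_{\mathbb Z,b}\|\le f'(\operatorname{dist}(b,I^c))$. Moreover $\alpha_I(A)=(\alpha_{I_1}\otimes\alpha_{I_2})(v_{I,b}Av_{I,b}^*)$.

**(F3)** Let $H$ be $f$-decaying, let $V$ be $\varepsilon f$-decaying with $\varepsilon\le1$, and let $\gamma>0$. Put $H^\Lambda_s=\sum_{I\subset\Lambda}(H_I+sV_I)$. For a suitable rapidly decaying function $w_\gamma$, the quasi-adiabatic generator
$$D^\Lambda(s)=\int w_\gamma(u)\,e^{iuH_s^\Lambda}\Big(\sum_{I\subset\Lambda}V_I\Big)e^{-iuH_s^\Lambda}\,du$$
transports the ground vector of $H_s^\Lambda$, as long as the lowest eigenvalue is simple with gap at least $\gamma$. With or without a gap, $D^\Lambda$ is $\varepsilon f'$-decaying. As $\Lambda\uparrow\mathbb Z$ it converges termwise, and the limit is termwise continuous in $V$. (For the decay, truncate the interaction at range $\sqrt r$. This shows that spreading beyond distance $r$ in time $|u|\le r^{1/4}$ is $O(r^{-\infty})$.)

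We also use two theorems.

**(F4)** [BR, Theorem 6.2.58] For finitely supported $h$, every minimizer of $\nu(h)$ among translation-invariant states is a ground state.

**(F5)** [DFC, main theorem] A state satisfying (1) for a bounded finite-range interaction on a chain is *short-range entangled*: it equals $\phi\circ\alpha$ for some pure product state $\phi$ and some LGA $\alpha$.

In (F5), neither $\phi$ nor $\alpha$ need have any symmetry.

Finally, for unit vectors $\xi,\xi'$ there is a unitary $Z$ with $Z\xi=\xi'$ and $\|Z-1\|\le\|\xi-\xi'\|$, acting only on their span. Any unitary matrix $Z$ has a logarithm of norm at most $\frac\pi2\|Z-1\|$.

## 3. Stability

### 3.1 Normal form

Fix a pure product state $\phi$ with on-site vectors $|0\rangle$. Put
$$n_j=1-|0\rangle\langle0|_j,\qquad N_I=\sum_{j\in I}n_j,\qquad Q_I=1-|0\rangle\langle0|_I\le N_I,$$
and $N=\sum_j n_j$. Let $\mathbb E_I=\mathrm{id}_I\otimes\phi_{I^c}$. For an interaction $H$, define
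$$\hat H^I=\sum_J(\mathbb E_I-\phi)(H_J),\qquad \hat H_{[a,b]}=\hat H^{[a,b]}-\hat H^{[a+1,b]}-\hat H^{[a,b-1]}+\hat H^{[a+1,b-1]},$$
where empty intervals contribute $0$. Then $\hat H^I=\sum_{J\subset I}\hat H_J$. Only terms with $J\supset I$ contribute to $\hat H_I$, so $\|\hat H_I\|\le4\sum_{J\supset I}\|H_J\|$.

For $A\in\mathcal A_I$ we have $[\hat H^I,A]=\mathbb E_I[H,A]$. Hence $\hat H=\sum_I\hat H_I$ defines the same derivation as $H$. If $H=\sum_jh_j$ with uniformly local terms, summing the tails at the two ends of $I$ gives
$$\Big\|\hat H^I-\sum_{j\in I}\big(h_j-\phi(h_j)\big)\Big\|\le C,\tag{2}$$
with $C$ independent of $I$.

Suppose $\phi([H,\cdot])=0$, as holds when $\phi$ is a ground state. Then $\hat H^I|0\rangle=0$, and hence $\hat H_I|0\rangle=0$, for all $I$. It follows that
$$\pm\hat H_I\le\|\hat H_I\|N_I,\qquad \phi(A^*[H,A])=\phi(A^*\hat H^IA)\quad(A\in\mathcal A_I).\tag{3}$$

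### 3.2 Coercivity

Call $H$ *coercive* if there are a pure product state $\phi$, an LGA $\alpha$ and $c>0$ such that
$$\phi(A^*[\alpha(H),A])\ge c\,\phi(A^*[N,A])\tag{4}$$
for all finitely supported $A$. This is a quantum Peierls condition. Equivalently, $\phi$ is a ground state of $\alpha(H)$ and the normal form of $\alpha(H)$ satisfies $\hat H^I\ge cN_I$ for all $I$. Coercivity is preserved by LGAs and by stacking.

**Lemma 1.** A coercive interaction has the unique ground state $\phi\circ\alpha$, with gap $c$.

*Proof.* We may take $\alpha=\mathrm{id}$. The gap follows from $N_I\ge Q_I$.

Let $\nu$ be any ground state. Sum the ground state inequality over $A_k=|0\rangle\langle k|$, where $|k\rangle$ runs through an orthonormal basis of $\mathfrak h_I$. This gives $\sum_J(\nu'-\nu)(\hat H_J)\ge0$ for $\nu'=\phi_I\otimes\nu|_{I^c}$. Since $\nu'(n_j)\le\nu(n_j)$, (3) yields
$$c\,\nu(N_I)\le\nu(\hat H^I)\le2\sum_{J\text{ meets }I\text{ and }I^c}\|\hat H_J\|\,\nu(N_J).$$
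The right side is bounded uniformly in $I$, so $\sum_j\nu(n_j)<\infty$. The right side therefore tends to $0$ as $I\uparrow\mathbb Z$. Thus every $\nu(n_j)$ vanishes, and $\nu=\phi$. ∎

The next proposition is the main new step towards Theorem A.

**Proposition 2.** A self-adjoint $h\in\mathcal A_\infty$ is coercive if and only if $\nu(h)$ has a unique minimizer $\omega$ among translation-invariant states, and $\omega$ is short-range entangled and has a gap.

*Proof.* Suppose $h$ is coercive. Its unique ground state $\omega=\phi\circ\alpha$ is translation invariant and has a gap. Let $\nu$ be translation invariant with $\nu(h)\le\omega(h)$. By (2), $\sum_j\nu(\alpha^{-1}n_j)<\infty$. For fixed finitely supported $A$, the operators $\alpha(\tau^jA)$ are uniformly local at $j$. Hence $(\nu-\omega)(\tau^jA)\to0$ as $j\to\infty$, and $\nu=\omega$.

Conversely, write $\omega=\phi\circ\alpha$, and let $\hat H$ be the normal form of $\alpha(H)$. By (3), the gap says that
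$$\hat H^I\ge\gamma Q_I.\tag{5}$$

*Claim.* For each $\epsilon>0$ there is $k$ such that
$$k\hat H^I\ge N_I-\epsilon|I|\qquad\text{whenever }|I|\ge k.\tag{6}$$

If not, there are intervals $I_k$ with $|I_k|\ge k$ and states $\mu_k$ with
$$\mu_k(N_{I_k})>\epsilon|I_k|,\qquad \mu_k(\hat H^{I_k})\le|I_k|/k.$$
Put $\nu_k=|I_k|^{-1}\sum_{j\in I_k}\mu_k\circ\alpha\circ\tau^j$. Every weak\* limit point $\nu$ of this sequence is translation invariant, and (2) gives $\nu(h)\le\omega(h)$. So $\nu_k\to\omega$.

The positive operators $m_j=\tau^{-j}\alpha^{-1}(n_j)$ satisfy $\omega(m_j)=0$ and lie in a norm-compact set. Choose a finite $\epsilon/2$-net among them, and let $M$ be its sum. Then $m_j\le M+\epsilon/2$ for all $j$, and $\omega(M)=0$. Therefore
$$\epsilon<\mu_k(N_{I_k})/|I_k|\le\nu_k(M)+\epsilon/2\longrightarrow\epsilon/2.$$
This contradiction proves the claim.

Choose $C_1>0$ with $\sum_{J\ni j}|J|\,\|\hat H_J\|\le C_1$ for all $j$, and take $\epsilon=\gamma/(4C_1)$. Compress (6) by $Q_I$ and use (5). For a sufficiently large fixed $L$ and all $|I|=L$,
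$$N_I\le k\hat H^I+\epsilon LQ_I\le\Big(k+\frac{\epsilon L}\gamma\Big)\hat H^I\le\frac L{2C_1}\hat H^I.$$
As in Knabe's method [Kn], sum over all intervals of length $L$. We regard the sums as quadratic forms on finitely supported excitations of $\phi$. We have $\sum_IN_I=LN$, and (3) gives
$$\sum_I\hat H^I=L\hat H-\sum_J\min(L,|J|-1)\hat H_J\le L\hat H+C_1N.$$
Hence $N\le\frac L{2C_1}\hat H+\frac12N$. This is (4) with $c=C_1/L$. ∎

**Proposition 3.** Let $H$ be coercive with data $(\phi,\alpha,c)$, and let $f$ be a decay function. For sufficiently small $\varepsilon$ and every $\varepsilon f$-decaying $V$, the interaction $H+V$ is coercive with data $(\phi,\zeta_V\circ\alpha,3c/4)$. The LGAs $\zeta_V$ have generators with a common decay function, termwise continuous in $V$.

*Proof.* We use the continuity argument of [BH]. By (F1) we may assume $\alpha=\mathrm{id}$ and $H=\hat H$. Then $H_0^\Lambda\ge cN_\Lambda$ and $H_0^\Lambda|0\rangle=0$.

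Let $Z_s$ be the evolution in (F3) with $\gamma=c/2$. By (F1),
$$W_s=Z_s^*H_s^\Lambda Z_s-H_0^\Lambda$$
is $\varepsilon f'$-decaying, uniformly in $\Lambda$ and $s$.

Suppose the two lowest eigenvalues stay at least $c/2$ apart up to time $s$. Then $|0\rangle$ is an eigenvector of $W_s$. Applying (3) to $W_s$ gives $\pm(W_s-\phi(W_s))\le C\varepsilon N_\Lambda$. If $C\varepsilon\le c/4$, then
$$Z_s^*H_s^\Lambda Z_s-\phi(W_s)\ge\tfrac34c\,N_\Lambda,$$
and the left side annihilates $|0\rangle$. So the gap at time $s$ is at least $3c/4$. By continuity of eigenvalues, the inequality holds for all $s\in[0,1]$.

Write the case $s=1$ in the form (4) and let $\Lambda\uparrow\mathbb Z$. By (F1) and (F3), this gives the assertion, with $\zeta_V$ generated by $\lim_\Lambda D^\Lambda$. ∎

**Proof of Theorem A.** By (F4), (F5) and Proposition 2, $H$ is coercive. Apply Proposition 3 and Lemma 1. ∎

### 3.3 From paths of states to finite-range homotopies

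We record two consequences.

**Openness.** The coercive $h$ form an open subset of the self-adjoint part of $\mathcal A_\infty$. Indeed, if $h_n\to h$, the differences are $f$-local for one $f$ and have norms $\varepsilon_n\to0$. They are therefore $\sqrt{2\varepsilon_n}\sqrt f$-local, and Proposition 3 applies.

**Convexity.** The barycenter of a probability measure on a compact set of coercive $h$ with a common ground state is coercive. Indeed, the optimal gap is a positive, upper semicontinuous function on this set. Both (1) and strict minimization survive integration, and Proposition 2 applies.

**Lemma 4.** Let $h^0,h^1$ be families on the same representation $\mathfrak h$. Let $\Psi_y$, $y\in Y=X\times[0,1]$, be a weak\*-continuous homotopy between their ground states. Suppose each $\Psi_y$ is the ground state of a member of one compact set $\mathcal C\subset\mathcal A_\infty$ of $G$-invariant coercive elements. Then $h^0$ and $h^1$ are homotopic.

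*Proof.* Enlarge $\mathcal C$ to contain both families. The set
$$\mathcal Z=\{(y,h)\in Y\times\mathcal C:\Psi_y\text{ is a ground state of }h\}$$
is compact.

There is $\epsilon>0$ such that a convex combination of elements $h_i$ is coercive whenever $(y_i,h_i)\in\mathcal Z$ and the $y_i$ are within $\epsilon$ of each other. Otherwise, regard a sequence of counterexamples with $\epsilon\to0$ as probability measures on $\mathcal Z$. A subsequence converges to a measure supported over one point of $Y$. Its barycenter is coercive by convexity, which contradicts openness.

A fine partition of unity now gives a continuous map from $Y$ to the $G$-invariant coercive elements. By the same choice of $\epsilon$, straight lines join its two ends to $h^0$ and $h^1$ through coercive elements.

Apply $E_{[-R,R]}$ to the concatenated homotopy. These maps commute with $G$ and converge to the identity uniformly on compact subsets of $\mathcal A_\infty$. For large $R$ they fix $h^0$ and $h^1$ and, by openness, preserve coercivity along the homotopy. ∎

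## 4. The invariants

Let $h_x$ be a family. Its ground states $\omega_x$ are invariant under $\tau$ and under the on-site action $\beta_g$ of $G$.

A *frame* over an open set $O\subset X$ is a presentation $\omega_x=\phi\circ\alpha_x$ whose generators have a common decay function and are termwise continuous in $x$. By Propositions 2 and 3, finitely many frames cover $X$.

### 4.1 Half-line states

Fix a frame and $x$, and let $I=(a,\infty)$. On the GNS space of $\phi|_I$, with vacuum $\eta$, let $\mathcal A_I$ act through $\alpha_I$. This representation is irreducible. Let $P_m$ be the finite-rank projection onto vectors that are in the product vacuum beyond $a+m$.

Consider the following conditions on a state $\rho$ of $\mathcal A_I$ and on a vector $\xi$:
$$\big\|(\rho-\omega_x)|_{(a+m,\infty)}\big\|\le f(m)\quad\text{for all }m,\tag{7}$$
$$\|\xi\|\le f(0),\qquad\|(1-P_m)\xi\|\le f(m)\quad\text{for all }m.\tag{8}$$

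The next lemma is a variant of arguments in [KSY]. The decay functions in its conclusions are independent of $a$ and $x$.

**Lemma 5.**

(a) A pure state satisfying (7) is represented by a unit vector satisfying (8).

(b) A vector satisfies (8) if and only if it equals $B\eta$ with $B\in\mathcal A_I$ local at $a$. For fixed $f$, one can choose $B$ norm-continuous in $(x,\xi)$. For a unit vector one can instead choose $B$ unitary, with no continuity claim.

(c) The state of a unit vector satisfying (8) satisfies (7).

*Proof.* (a) Let $\rho'=\rho\circ\alpha_I^{-1}$. By (F1) and (7), $\epsilon_m=\sum_{j>a+m}\rho'(n_j)$ decays rapidly. The state $\rho'$ is within $3\sqrt{\epsilon_m}$ of the normal state $\rho'|_{(a,a+m]}\otimes\phi$. So it is normal and, being pure, is given by a vector $\xi$. Finally, $\|(1-P_m)\xi\|^2\le\epsilon_m$.

(b) The "if" part follows from (F1). Conversely, regard $\xi_m=(P_m-P_{m-1})\xi$ as a vector on $(a,a+m]$, with $P_{-1}=0$, and take $B=\alpha_I^{-1}\big(\sum_m|\xi_m\rangle\langle0|\big)$.

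For the unitary version, normalize $P_m\xi$ for $m\ge m_0$, where $f(m_0)\le\frac12$. Rotate the vacuum to the first of these vectors, and each vector to the next, by unitaries on $(a,a+m]$. These unitaries are within $f'(m)$ of $1$. Apply $\alpha_I^{-1}$ to their convergent product.

(c) By (F2) with the cut at $a$, the state $\phi\circ\alpha_I$ satisfies (7). By (F2) with the cut at $a+\lfloor m/2\rfloor$, it factorizes between $B^*B$ and $\mathcal A_{(a+m,\infty)}$ up to $f'(m)$. Also, $B$ commutes with the unit ball of that algebra up to $f'(m)$. ∎

Write $\mathcal A_+=\mathcal A_{(0,\infty)}$. An *edge* over $O$ is a weak\*-continuous family of pure states $\rho_x$ of $\mathcal A_+$ that satisfies (7), with $a=0$, locally uniformly. Every frame provides the edge $\phi\circ\alpha_{x,(0,\infty)}$. The GNS spaces $(\mathcal K_x,\eta_x)$ of an edge form a continuous field, generated by the sections $A\eta_x$.

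**Lemma 6.** This field is locally trivial. For any two edges there are unitary $\mathcal A_+$-intertwiners $\mathcal K_x\to\mathcal K'_x$. They are unique up to phase and can locally be chosen strongly continuous. The same holds for edges that also depend on $g\in G$.

*Proof.* It suffices to compare an edge with a frame. By Lemma 5(a), $\rho_x$ is represented in the frame by a unit vector $\xi_x$. Locally these vectors satisfy (8) with one $f$, so they lie in a norm-compact set.

If $x_k\to x$, every limit point of $\xi_{x_k}$ represents $\rho_x$. By irreducibility it equals $\xi_x$ up to phase. Thus the ray of $\xi_x$ is continuous, and locally we may choose $\xi_x$ continuous. The unitaries $A\eta_x\mapsto A\xi_x$ give the required trivialization. Uniqueness is Schur's lemma. The same proof works with the extra parameter $g$. ∎

### 4.2 Definition of the index

Choose a finite good cover $(O_i)$ carrying edges, with fields $\mathcal K_i$. Overlaps are contractible, so there are continuous unitary intertwiners $W_{ij}:\mathcal K_j\to\mathcal K_i$.

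**The class $\delta$.** We have $W_{ij}W_{jk}=\lambda_{ijk}W_{ik}$ for a continuous $U(1)$-valued Čech cocycle $\lambda$. Let $\delta\in H^3(X;\mathbb Z)$ be its class.

**The classes $\sigma$ and $t$.** Here we follow [GSSV]. Apply Lemma 6 to $\rho_x\circ\beta_g^{-1}$. This gives unitaries $S_x(g)$ on $\mathcal K_x$ that implement $\beta_g$. They are unique up to phase and can be chosen continuous locally in $(g,x)$.

Near a point $x_0$, partition $G$ into finitely many Borel sets whose closures lie in domains of such choices. We obtain a lift that is Borel in $g$, and strongly continuous in $x$ uniformly in $g$. Its multiplier, defined by
$$S_x(g)S_x(g')=\mu_x(g,g')S_x(gg'),$$
is continuous in $x$ uniformly in $(g,g')$.

Near $x_0$, write $\mu_x/\mu_{x_0}=e^{i\vartheta_x}$ with $|\vartheta_x|<\pi/2$. The coboundary of $\vartheta_x$ lies in $2\pi\mathbb Z$ and has absolute value less than $2\pi$, so it vanishes. Put $a_x(g)=\int_G\vartheta_x(g,g')\,dg'$. Integrating the cocycle identity gives
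$$\vartheta_x(g,g')=a_x(g)+a_x(g')-a_x(gg').$$
So $e^{-ia_x}S_x$ has constant multiplier. In particular, $\sigma=[\mu_x]$ is constant on $X$.

Refine the cover and choose such lifts $S_i$, all with the same multiplier. Then
$$W_{ij}S_j(g)W_{ij}^*=t_{ij}(g)S_i(g).$$
Each $t_{ij}$ is a Borel homomorphism, hence a character. It is continuous in $x$, hence constant on the overlap. The $t_{ij}$ form a Čech cocycle, whose class is $t\in H^1(X;\widehat G)$.

**The classes $q$ and $c_1$.** Let $\mathcal A_+$ act on $\mathfrak h\otimes\mathcal K_x$, with site $1$ acting on $\mathfrak h$ and the other sites acting through $\tau^{-1}$. For a unit vector $e\in\mathfrak h$, the vectors $e\otimes\eta_x$ define an edge, because $\omega_x$ is translation invariant. By Lemma 6,
$$\mathcal L_x=\operatorname{Hom}_{\mathcal A_+}(\mathcal K_x,\mathfrak h\otimes\mathcal K_x)$$
is locally a line bundle. It is globally defined, since phases cancel in $J\mapsto(1\otimes W_{ij})JW_{ij}^*$. Let $c_1$ be its Chern class.

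The group acts on $\mathcal L_x$ by $J\mapsto(g\otimes S_x(g))JS_x(g)^*$. This action is jointly continuous, so it is given by a constant character $q$.

Any two systems of choices can be merged into one cover, so the five classes do not depend on the choices. They are natural under pullback and hence homotopy invariant. Tensoring edges shows that they are additive under stacking. They vanish on trivial chains. Thus $\operatorname{Ind}$ is a homomorphism on phases.

## 5. A family with zero index is trivial

**Proposition 7.** If $\operatorname{Ind}(h)=0$, then $h$ is in the phase of a trivial chain.

### Step 1. Global half-line spaces

Use edges that come from frames. Since $\delta=0$, we can rephase the $W_{ij}$ so that they glue the fields into a Hilbert bundle $\mathcal K^+$.

Since $\sigma=0$ and $t=0$, we can take the $S_i$ to be linear representations and multiply them by characters so that they glue to an action $S^+$. Borel unitary representations on separable Hilbert spaces are continuous. Since $S^+$ is also continuous in $x$ uniformly in $g$, it is jointly continuous.

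Since $c_1$ and $q$ vanish, there is a continuous family of $G$-equivariant unitary intertwiners $J:\mathcal K^+\to\mathfrak h\otimes\mathcal K^+$. Write $J_n:\mathcal K^+\to\mathfrak h^{\otimes n}\otimes\mathcal K^+$ for its iterates.

Section 4.1 applies equally to the left half-line. In each frame, the vector $\Omega=v_{\mathbb Z,0}^*(\eta^-\otimes\eta^+)$ represents $\omega_x$. Fix the phases of the left transition maps and the left symmetry operators by requiring that their tensor products with the right ones preserve $\Omega$. The cocycle and group laws on the left then follow from those on the right. We obtain a $G$-Hilbert bundle $\mathcal K^-$ and an invariant section $\Omega$ of $\mathcal K^-\otimes\mathcal K^+$.

### Step 2. A symmetric cut

Call a continuous section *localized* if it satisfies (8) locally uniformly in a frame. By Lemma 5, this does not depend on the frame. It is preserved by $S^\pm(g)$ uniformly in $g$, because $S(g)B\eta=\beta_g(B)S(g)\eta$.

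For each $x_0$, choose a localized section $\xi$ of $\mathcal K^+$ with $\xi(x_0)\ne0$. By the Peter–Weyl theorem, there are a finite-dimensional representation $\mathfrak e$ and a vector $w\in\mathfrak e$ such that
$$\int_GS^+(g)\xi\otimes gw\,dg$$
is nonzero at $x_0$, and hence near $x_0$. Finitely many such neighborhoods cover $X$. Do the same for $\mathcal K^-$, and let $\mathfrak e_i$ be the representations used.

Stack with a trivial chain on $\mathbb C\oplus\overline{\mathfrak h}\oplus\bigoplus_i\mathfrak e_i$ whose ground vector lies in $\mathbb C$. Place each $\mathfrak e_i$ in the new spin adjacent to the cut. The averaged sections on each side are now mutually orthogonal, so their sum vanishes nowhere.

Keep the old notation for the stacked system. After normalizing, we have invariant localized unit sections $l$ of $\mathcal K^-$ and $r$ of $\mathcal K^+$. Their states $\rho^-$ and $\rho^+$ satisfy (7), or its mirror image, uniformly in $x$. The on-site space now also contains an invariant unit vector $e$.

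By Lemma 5(b), locally $l\otimes r=B^-B^+v_{\mathbb Z,0}\Omega$ with $B^\pm$ continuous and uniformly local. The equation $T\Omega=l\otimes r$ is linear in $T$. We may therefore glue its local solutions by a partition of unity and average over $G$. This gives $G$-invariant operators $T_x$, continuous in $x$ and uniformly local at $0$, such that
$$\omega_x(T_x^*\,\cdot\,T_x)=\rho_x^-\otimes\rho_x^+.\tag{9}$$

Define
$$\psi'_n(x)=(1\otimes\langle r_x|)\,J_n\,E_{(0,\infty)}(\tau^nT_x)\,r_x\in\mathfrak h^{\otimes n}.\tag{10}$$
These vectors are $G$-invariant and continuous in $x$.

### Step 3. Preparing the segment vectors

Fix $x$ and one of the finitely many frames containing it. For $I=(a,b]$, put $n=b-a$ and $\eta_I=U_I|0\rangle$. In this step, $\approx$ means equality up to $f'(n)$, uniformly in $a$ and $x$.

Let $\mathcal K_a$ be a copy of $\mathcal K_x^+$ on which $\mathcal A_{(a,\infty)}$ acts through $\tau^{-a}$. Let $r_a\in\mathcal K_a$ be the copy of $r_x$. The maps $J_n$ give associative identifications $\mathcal K_a=\mathfrak h_I\otimes\mathcal K_b$.

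By translation invariance, the state of $r_a$ satisfies (7) uniformly in $a$. Lemma 5 gives unitaries $R_a\in\mathcal A_{(a,\infty)}$, uniformly local at $a$, such that $\eta_a=R_a^*r_a$ represents $\phi\circ\alpha_{(a,\infty)}$. By (F2) and irreducibility,
$$v_{(a,\infty),b}\,\eta_a=z(a,b)\,\eta_I\otimes\eta_b,\qquad|z(a,b)|=1.\tag{11}$$

For $a<b<c$, the definition of $v$ gives
$$v_{(b,\infty),c}\,v_{(a,\infty),b}=v_{(a,c],b}\,v_{(a,\infty),c}.$$
Hence $z(a,c)=z(a,b)z(b,c)$, so $z(a,b)=z_b/z_a$ for some phases $z_a$. Replacing $R_a$ by $\bar z_aR_a$, we may assume $z\equiv1$.

Similarly, choose unitaries $L_b\in\mathcal A_{(-\infty,b]}$, uniformly local at $b$, that turn $\phi\circ\alpha_{(-\infty,b]}$ into $\rho^-\circ\tau^{-b}$. By (9), the operators $\tau^b(T)$ and $L_bR_bv_{\mathbb Z,b}$ produce the same state from the pure state $\omega_x$. After adjusting the phase of $L_b$, their difference $D_b$ satisfies $\omega_x(D_b^*D_b)=0$. Since $D_b$ is uniformly local at $b$, condition (7) gives $E_{(a,\infty)}(D_b)r_a\approx0$.

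Taking polar parts of truncations, choose unitaries
$$R_a^{(m)}\in\mathcal A_{(a,a+m]},\qquad L_b^{(m)}\in\mathcal A_{(b-m,b]}$$
within $f'(m)$ of $R_a$ and $L_b$, with $R_a^{(0)}=L_b^{(0)}=1$. By (F2) and (11),
$$\begin{aligned}E_{(a,\infty)}(\tau^bT)\,r_a&\approx L_b^{(n)}R_b\,v_{(a,\infty),b}\,R_a\eta_a\\&\approx L_b^{(n)}R_bR_a^{(n)}\,v_{(a,\infty),b}\,\eta_a\\&=\big(L_b^{(n)}R_a^{(n)}\eta_I\big)\otimes r_b.\end{aligned}$$
Comparing with (10), we get $\psi_n'\approx L_b^{(n)}R_a^{(n)}\eta_I$.

In particular, there is $n_0\ge2$, independent of $x$, such that $\|\psi'_n\|\ge\frac12$ for $n\ge n_0$. Put $\psi_n=\psi'_n/\|\psi'_n\|$ for $n\ge n_0$, and $\psi_n=e^{\otimes n}$ for $n<n_0$. Then there are unitaries $Z_I\in\mathcal A_I$ with
$$\psi_n=Z_I\,L_b^{(n)}R_a^{(n)}\,U_I|0\rangle,\qquad\|Z_I-1\|\le f'(n).\tag{12}$$

This is an exact equality, including the phase. The left side is $G$-invariant, continuous in $x$, and independent of the position of $I$. The factors on the right need not have any of these properties.

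### Step 4. Superposing the cuts

This construction is in the spirit of decorated domain walls [CLV]. Add a *flag* qubit at each site, on which $G$ acts trivially. The projection $s_j=|1\rangle\langle1|_j$ marks a cut between $j$ and $j+1$. Let
$$\Pi_{(a,b]}=\prod_{a<j<b}(1-s_j).$$

Define an LGA $\Gamma$ by running four stages in order.

1. Evolve with the terms $\Pi_IF_I(s)$, where $F$ is the generator of the frame.
2. For $m=1,2,\dots$ in turn, and for all $a$, apply $R_a^{(m)}R_a^{(m-1)*}$ controlled on $s_a\Pi_{(a,a+m]}$. Give step $m$ the duration $1/(m(m+1))$.
3. In the same way, apply $L_b^{(m)}L_b^{(m-1)*}$ controlled on $s_b\Pi_{(b-m,b]}$.
4. For all $I=(a,b]$, apply $Z_I$ controlled on $s_as_b\Pi_I$.

In stages 2–4, use logarithms of smallest norm as generators. These norms decay rapidly, which absorbs the factors $m(m+1)$. Hence $\Gamma$ has a generator whose decay function is independent of $x$.

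Every term is diagonal in the flags. For fixed flags, no term crosses a cut, and the evolution on each finite segment is the unitary in (12).

For $0\le\theta\le\pi/2$, let $|\theta\rangle=\cos\theta\,|0\rangle+\sin\theta\,|1\rangle$ and
$$\Psi_{x,\theta}=\big(\phi\otimes|\theta\rangle\langle\theta|^{\otimes\mathbb Z}\big)\circ\Gamma.$$
Then $\Psi_{x,0}$ is $\omega_x$ with all flags empty. At the other end, $\Psi_{x,\pi/2}$ is the product state with on-site vector $e\otimes|1\rangle$.

Let $\theta>0$, and let $A$ be supported in a finite interval $\Lambda$. Decompose according to the nearest occupied flags $a,b$ to the left and right of $\Lambda$. These exist with probability one, and the corresponding projections commute with $A$ and are fixed by $\Gamma$. By (12),
$$\Psi_{x,\theta}(A)=\sin^4\theta\sum_{a<\Lambda<b}\Big\langle\Xi_{ab},\ A\prod_{j\in(a,b)\setminus\Lambda}(1-s_j)\ \Xi_{ab}\Big\rangle,\tag{13}$$
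where
$$\Xi_{ab}=\sum_{\Sigma\subset(a,b)}(\sin\theta)^{|\Sigma|}(\cos\theta)^{b-a-1-|\Sigma|}\ |\Sigma\rangle\otimes\bigotimes_I\psi_{|I|}(x).$$
Here $I$ runs over the segments into which $\Sigma$ cuts $(a,b]$.

Formula (13) involves only the vectors $\psi_n(x)$. So $\Psi_{x,\theta}$ is translation invariant, $G$-invariant, and independent of the frame. The series is dominated by a geometric series, so it is continuous in $x$ for each $\theta>0$.

### Step 5. A translation-invariant generator

Let $Y_j$ be the Pauli $y$ matrix of flag $j$, and put $k_j=\Gamma^{-1}(Y_j)$. These operators are uniformly local, also uniformly in $x$. Since $|\theta\rangle=e^{-i\theta Y}|0\rangle$,
$$\frac d{d\theta}\Psi_{x,\theta}(A)=\sum_j\Psi_{x,\theta}(i[k_j,A])\qquad(A\in\mathcal A_\infty).\tag{14}$$
The right side is bounded uniformly in $x$ and $\theta$. Therefore $\Psi_{x,\theta}$ is jointly weak\*-continuous, including at $\theta=0$.

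For $0<\theta<\pi/2$, put $d_j=(\cot\theta)s_j-(\tan\theta)(1-s_j)$. Then $-iY_j|\theta\rangle=d_j|\theta\rangle$ and $\Gamma(d_j)=d_j$. Hence
$$\Psi_{x,\theta}(i[k_j,A])=\Psi_{x,\theta}(d_jA+Ad_j).$$
The state is invariant under $\tau$ and $G$, and $d_j=\tau^j\beta_g(d_0)$. So this identity, and with it (14), remains true when $k_j$ is replaced by $\tau^j(k)$, where
$$k=\int_G\beta_g(k_0)\,dg.$$

Let $\kappa_\theta^k$ be the dynamics generated by $\sum_j\tau^j(k)$. By (14), $\Psi_{x,\theta}\circ\kappa^k_{-\theta}$ has zero derivative on $\mathcal A_\infty$. Thus
$$\Psi_{x,\theta}=\Psi_{x,0}\circ\kappa_\theta^k.$$
In particular, $\Psi_{x,\theta}$ is the ground state of the $G$-invariant coercive element $\kappa^k_{-\theta}(h_x+s_0)$.

The operator $k$ need not be continuous in $x$, but it lies in a fixed compact set of $G$-invariant self-adjoint elements of $\mathcal A_\infty$. Let $k$ range over that set and let $x,\theta$ vary. By (F1), the elements $\kappa^k_{-\theta}(h_x+s_0)$ then form a compact set of $G$-invariant coercive elements.

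Lemma 4 now gives a homotopy from $h_x+s_0$ to the trivial chain with ground vector $e\otimes|1\rangle$. This proves Proposition 7. ∎

## 6. Every index occurs

**The classes $q$ and $c_1$.** Embed a given line bundle in $X\times\mathbb C^p$, and let $G$ act by the scalar character $q$. Let $h_x$ be the projection onto the orthogonal complement of the fibre. The product ground state gives a global invariant edge, and $\mathcal L$ is the given bundle. The index is $(0,q,0,c_1,0)$.

**The class $\sigma$.** Apply Peter–Weyl to the central extension defined by $\sigma$. This gives a finite-dimensional projective representation $\mathfrak e$ of class $\sigma$. Take $\mathfrak h=\mathfrak e\otimes\overline{\mathfrak e}$, with a maximally entangled invariant vector on each bond, and let $h$ project onto its orthogonal complement. The right half-chain has one unpaired copy of $\mathfrak e$. This constant family has index $(\sigma,*,0,0,0)$.

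**The classes $t$ and $\delta$.** Represent them by alternating cocycles $t_{ij}$ and $\lambda_{ijk}$ on a good cover $O_1,\dots,O_p$. Let $(\chi_i)$ be a partition of unity with $\operatorname{supp}\chi_i\subset O_i$.

On $\mathfrak h=\mathbb C^p\otimes\mathbb C^p$, let $G$ act on $|i,j\rangle$ by $t_{ij}$, and trivially if $O_i\cap O_j=\varnothing$. Join the right factor of each site to the left factor of the next by
$$b_x=\sum_i\sqrt{\chi_i(x)}\,|i,i\rangle.$$
For $x\in O_m$, apply at every site the diagonal unitary with entries $\lambda_{mij}(x)$. Only entries with $\chi_i(x)\chi_j(x)\ne0$ affect the state. Locally they extend to a continuous diagonal unitary.

The cocycle identities give
$$\lambda_{m'ij}=\lambda_{mij}\,\lambda_{m'mj}/\lambda_{m'mi},\qquad t_{ij}=t_{mj}/t_{mi}.$$
The ratios telescope along the chain. So the state is independent of $m$ and is $G$-invariant.

Locally in $X$, it is the ground state of a continuous nearest-neighbor interaction, namely the conjugate of $1-|b_x\rangle\langle b_x|$ by these unitaries. This interaction is coercive, as one sees by undoing the site unitaries and rotating each bond to a product vector. Average over $G$ and glue with a partition of unity. By convexity (§3.3), the result is a family.

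Define an edge over $O_m$ by the same construction on the half-chain, with the unpaired left factor in the state $|m\rangle$. This edge is $G$-invariant, so $\sigma=0$, and we may take $S_m$ to fix its cyclic vector $\eta_m$. On overlaps, consider the operator on site $1$
$$B_{m'm}=\sum_{j:\chi_j(x)\ne0}\lambda_{mm'j}(x)\,|m',j\rangle\langle m,j|.$$
It turns edge $m$ into edge $m'$, so we may take $W_{mm'}A\eta_{m'}=AB_{m'm}\eta_m$. Directly,
$$B_{m''m'}B_{m'm}=\lambda_{mm'm''}B_{m''m},\qquad\beta_g(B_{m'm})=t_{m'm}(g)B_{m'm}.$$
These identities say that the cocycles of §4.2 are exactly $\lambda$ and $t$. The index is $(0,*,t,*,\delta)$.

**Proof of Theorem B.** Stacking the three kinds of examples shows that $\operatorname{Ind}$ is onto. Suppose $\operatorname{Ind}(h)=\operatorname{Ind}(h')$, and choose $h''$ with the opposite index. Proposition 7 gives $[h]+[h'']=0=[h'']+[h']$. Hence
$$[h]=[h]+[h'']+[h']=[h'].\qquad∎$$
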